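\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,enumerate}
\usepackage{a4,parskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}

\begin{document}

\begin{center}
\LARGE{\textbf{On a Sturm bound for newforms which is independent of the weight}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.7cm}
\begin{small}
Abstract. We prove that a newform of level $N$ and given character is determined by its first $O(N(\log N)^3\log\log N)$ Fourier coefficients, whatever its weight. If $N>5$ is prime to 5, then $25\,[\SL_2(\Z):\Gamma_0(N)]$ coefficients suffice. This follows from a version of Sturm's theorem for the eigenvectors of a single Hecke operator $T_p$ in which the weight does not appear. The main tool is a $q$-expansion principle for the mod $p$ cohomology of the tower of modular curves. It requires no hypothesis on the residual Galois representations.
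\end{small}

\section{Introduction}

By a theorem of J. Sturm \cite{St}, a cusp form of weight $k$ for $\Gamma_0(N)$ is determined by its first $k\psi(N)/12$ Fourier coefficients, where $\psi(N)=[\SL_2(\Z):\Gamma_0(N)]$. For general forms the factor $k$ cannot be avoided, but newforms seem to behave very differently. Let $n_0(N,k)$ be the number of initial coefficients needed to distinguish the newforms of weight $k$ for $\Gamma_0(N)$. S. Chow and A. Ghitza \cite{CG} ask how far Sturm's bound can be lowered for $n_0(N,k)$. Their computations suggest that it does not grow with $k$ at all. For squarefree $N$ and large even $k$ they conjecture that it is the least prime not dividing $N$.

Forms of different weights are easily separated (cf. \cite{M}, \cite{Gh}). For equal weights, the bounds from Rankin-Selberg theory are powers of $k$ (cf. \cite{Sen}), and under the generalised Riemann hypothesis they are powers of $\log kN$ (cf. \cite{GH}). In level one very few coefficients suffice, because the $p$-adic theory is explicit for small $p$ (cf. \cite{Ch}, \cite[Thm. 2]{Ji}). In general, some bound depending only on $N$ can be extracted from the Faltings-Serre method, since there are only finitely many mod $p$ eigensystems of level $N$ \cite{Jo}. This requires Chebotarev's theorem in number fields whose degree is only known to be at most exponential in a power of $N$. No bound which is independent of $k$ and polynomial in $N$ seems to have been known, even under the Riemann hypothesis.

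We prove such a bound unconditionally. For $N\geq 5$ and a prime $p\geq 5$ not dividing $N$, put
\[
B=\frac{p^2(p+1)}{6}\,\psi(N).
\]
We show that a non-zero cusp form of level $N$, of any character and any weight $k\geq 2$, vanishes at infinity to order at most $B$ as soon as it is an eigenvector of $T_p$ (Theorem 5). Applied to the difference of two newforms, this gives $n_0(N,k)\leq B$ for all $k$ (Theorem 6). Thus the weight can be removed from Sturm's bound at the cost of a factor $O((\log N)^3)$. The exact value conjectured in \cite{CG} remains open.

As in the Faltings-Serre method (cf. \cite{Se1}, \cite[\S 5]{S}), we divide the difference of the two forms by the largest possible power of a prime and study its reduction. We then locate this reduction in the cohomology of one modular curve of level $Np^3$, so that Sturm's theorem in weight 2 takes the place of Chebotarev's. Classes of all weights are compared inside the cohomology of the modular tower, following M. Emerton \cite{E}. To read off Fourier coefficients there, we restrict classes to the cusps and decompose them according to the powers of $q$. This construction is due to P. Colmez and S. Wang \cite{CW}, who also compute it on classical forms. They prove injectivity results at non-Eisenstein maximal ideals, integrally under a further genericity condition. We cannot impose such conditions, so in section 4 we determine the kernel of the restriction completely. At the supersingular points we pass to invariants of the pro-$p$ Iwahori group, as P. Chojecki \cite{Cho} did for the Lubin-Tate tower.

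\section{The construction}

We fix $N\geq 5$ and a prime $p\geq 5$ not dividing $N$. Let $L/\Q_p$ be a finite extension with integers $\OO$, uniformiser $\varpi$ and residue field $\F$. We identify $\F$ with $\varpi^{-1}\OO/\OO$ and put $\GG=\Gal(\bar\Q_p/\Q_p)$. Cohomology and connected components of curves over $\Q_p$ are always taken over $\bar\Q_p$. On power series we write $\bU_\ell\sum a_nq^n=\sum a_{\ell n}q^n$ and $\bV_\ell\sum a_nq^n=\sum a_nq^{\ell n}$.

\subsection{The tower}

Let $Y/\Q_p$ classify elliptic curves $E$ with an embedding $i:\mu_N\rightarrow E$, and let $Y(p^j)$ be its cover of full level $p^j$. The limit $\tilde Y$ of these curves classifies triples $(E,i,\alpha)$, where $\alpha$ is an isomorphism from $\Z_p^2=\Z_pe_1\oplus\Z_pe_2$ to the Tate module of $E$. The group $G=\GL_2(\Z_p)$ acts by $\alpha\mapsto\alpha\circ g$. For a torsion $\OO$-module $A$ we put
\[
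H(A)=\HH^1(\tilde Y,A)=\varinjlim_j\HH^1(Y(p^j),A).
\]
This carries commuting actions of $G$, of $\GG$ and of the following operators. For a prime $\ell\neq p$, consider the isogenies $\phi:E\rightarrow E'$ of degree $\ell$ for which $\phi i$ is injective. Then $T_\ell$ is the pull-back from $(E',\phi i,\phi\alpha)$, followed by the trace to $(E,i,\alpha)$. For $d$ prime to $Np$, the operator $\langle d\rangle$ is the pull-back from $(E,di,d\alpha)$.

We will use the two subgroups
\begin{eqnarray*}
K&=&\{g\in G:~g_{11}\equiv 1,~g_{21}\equiv 0 \bmod p\},\\
K'&=&\{g\in G:~g_{11}\equiv 1,~g_{21}\equiv 0 \bmod p^2,~~g_{12}\equiv 0\bmod p\}
\end{eqnarray*}
and their intersections $I$ and $I'$ with $\SL_2(\Z_p)$. The quotient $Y_K=\tilde Y/K$ is the modular curve for $\Gamma_1(Np)$. Dividing $E$ by the subgroup of order $p$ determined by $\alpha(e_2)$ identifies $Y_{K'}=\tilde Y/K'$ with the modular curve for
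\[
\Gamma'=\Gamma_1(Np^2)\cap\Gamma_0(p^3).
\]
Under this identification $T_\ell$ and $\langle d\rangle$ become the classical operators. Both $K$ and $K'$ contain $D=\diag(1,\Z_p^\times)$, which permutes the connected components of $\tilde Y$ simply transitively. So each component is a Galois cover of $Y_K$ with group $I$, and its quotient by $I'$ is $Y_{K'}$.

\subsection{The integral models}

Let $\XX_j$ and $\XX_K$ be the normalisations of the smooth curve $X_1(N)$ over $\bar\Z_p$ in $Y(p^j)$ and in $Y_K$. We need the following facts (cf. \cite[10.9.1, 12.6.1, 13.7.6, 13.11.4]{KM} and \cite[\S 7]{Gr}).

\begin{enumerate}[(M1)]
\item The connected components of $\XX_j$ are defined over $\Z_p[\zeta_{p^j}]$. They are smooth outside the supersingular points of the special fibre. At the cusps above $\infty$, a local parameter is given by $q^{1/p^j}$.
\item The special fibre of a connected component is a union of smooth Igusa curves, indexed by $\mathbb{P}^1(\Z/p^j)$. It has exactly one point above each supersingular point of $X_1(N)$. The stabiliser of an Igusa curve in $\SL_2(\Z/p^j)$ is the corresponding Borel subgroup. The stabiliser of a non-supersingular geometric point on it is the unipotent radical.
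\item At a supersingular point, $\XX_K$ is \'etale locally given by $z_1z_2=1-\zeta_p$.
\end{enumerate}

Let $M$ be a discrete $p$-primary $I$-module, viewed as a sheaf on $Y_K$. We denote by $\Psi^n(M)$ the restriction to the special fibre of its $n$-th direct image under $Y_K\rightarrow\XX_K$. For a geometric point $s$ of the special fibre, let $\pi_s$ be the fundamental group of the preimage of $Y_K$ in the strict henselisation at $s$. For $n\leq 1$ the stalk of $\Psi^n(M)$ at $s$ is $\HH^n(\pi_s,M)$. A curve over $\bar\F_p$ has $p$-cohomological dimension at most one \cite[X, 5.2]{SGA}. Thus proper base change and the Leray spectral sequence give an exact sequence
\begin{equation}\label{leray}
0\rightarrow\HH^1(\Psi^0(M))\rightarrow\HH^1(Y_K,M)\rightarrow\HH^0(\Psi^1(M))\rightarrow 0,
\end{equation}
where the outer groups are taken on the special fibre. If $M=C(K,A)$ is the module of locally constant functions on $K$, the middle term is $H(A)$ and the first one is $\varinjlim\HH^1(\XX_j,A)$.

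\subsection{The cusp}

Let $F$ run through the finite extensions of $\Q_p$ in $\bar\Q_p$. We define
\[
\DD_\infty=\mathrm{Spec}\bigcup_{F,j}\OO_F[[q^{1/p^j}]][\tfrac{1}{pq}],\qquad
\Lambda_\infty=\bigcup_{F,j}\big(1+q^{1/p^j}\OO_F[[q^{1/p^j}]]\big).
\]
We define $\DD$ and $\Lambda$ in the same way with $j=0$. A root of a series in $\Lambda_\infty$ which again lies in $\Lambda_\infty$ is given by the binomial formula, so it requires neither a larger $F$ nor a larger $j$. Since the rings $\OO_F[[q^{1/p^j}]]$ are factorial, Kummer theory gives
\begin{equation}\label{kummer}
\HH^1(\DD,A)=(q^{\Z}\times\Lambda)\otimes A(-1),\qquad \HH^1(\DD_\infty,A)=\Lambda_\infty\otimes A(-1).
\end{equation}
Fix a generator $\varepsilon=(\zeta_{p^j})_j$ of $\Z_p(1)$. The Tate curve with its canonical $\mu_N$ and with $\alpha(e_1)=\varepsilon$, $\alpha(e_2)=(q^{1/p^j})_j$ defines a morphism $\tau:\DD_\infty\rightarrow\tilde Y$. Its translates under $G$ account for all cusps above $\infty$. We are going to study
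\[
Z(A)=\{x\in H(A):~\tau^*(gx)=0\text{ for all }g\in G\}\qquad\text{and}\qquad Q(A)=H(A)/Z(A).
\]

\section{The Iwahori group}

In this section we prove three cohomological properties of the pro-$p$ group $I$. We write its elements as $g$ below, and single out three of them:
\[
g=\begin{pmatrix}1+pa&b\\pc&1+pd\end{pmatrix},\quad
u_+=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad
u_-=\begin{pmatrix}1&0\\p&1\end{pmatrix},\quad
t=\begin{pmatrix}1+p&0\\0&(1+p)^{-1}\end{pmatrix}.
\]
Let $U^+$, $U^-$ and $\langle t\rangle$ be the closed subgroups generated by $u_+,u_-$ and $t$. Then $I=U^-\langle t\rangle U^+$, and
\begin{equation}\label{conj}
t\,u_\pm t^{-1}=u_\pm^{(1+p)^{\pm 2}}.
\end{equation}
If $g'$ has the coordinates $a',b',c',d'$, then those of $gg'$ satisfy
\begin{equation}\label{mult}
\begin{array}{ll}
a(gg')\equiv a+a'+bc' \bmod p,\qquad& b(gg')=b+b'+p(ab'+bd'),\\
d(gg')\equiv d+d'+cb' \bmod p,& c(gg')=c+c'+p(ca'+dc').
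\end{array}
\end{equation}
So $b$ and $c$ mod $p$ are characters. Their common kernel is topologically generated by $u_\pm^p$ and $t$. The closed commutator subgroup contains $u_\pm^p$ by (\ref{conj}). It also contains $t$, because the commutator of $u_+$ and $u_-$ has $a\not\equiv 0 \bmod p$. Hence $I^{\mathrm{ab}}=(\Z/p)^2$.

It follows that no non-trivial character $I\rightarrow\Z/p$ lifts to $\Z/p^2$, i.e. the Bockstein map $\HH^1(I,\F_p)\rightarrow\HH^2(I,\F_p)$ is injective. As $p\geq 5$, the group $I$ is torsion-free. It is therefore a Poincar\'e group of dimension 3 (cf. \cite{L}, \cite[I.4.5]{Se2}). Thus $\HH^1$ and $\HH^2$ have the same dimension, and the Bockstein map is bijective.

Consequently every central extension $\tilde I$ of $I$ by $\Z/p$ is the pull-back of $\Z/p^2\rightarrow\Z/p$ under a character $\eta$ of $I$. Suppose that $U^+$ and $U^-$ lift isomorphically to closed subgroups of $\tilde I$ which are normalised by a preimage of $t$. Then (\ref{conj}) holds for the lifts of $u_\pm$, so their images in $\Z/p^2$ are killed by $p$. This means $\eta(u_\pm)=0$. Hence $\eta=0$, and the extension splits.

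Next let $I$ act on $C(I,\F)$ by right translation, and consider
\[
M_1=\langle 1,a,b,c,d\rangle_{\F}\subset C(I,\F).
\]
By (\ref{mult}) this is a submodule on which $(g-1)^3=0$ for all $g\in I$. The kernel of the action is defined by $a\equiv b\equiv c\equiv d\equiv 0 \bmod p$, so it equals $I'$. In particular, $I'$ is normal and $M_1$ is contained in $M_2=C(I/I',\F)$.

Again by (\ref{mult}), the Bockstein classes are spanned by the two cocycles $z(g,g')=ab'+bd'$ and $z(g,g')=ca'+dc'$. In $C(I,\F)$, any cocycle $z$ is the coboundary of $g\mapsto z(\,\cdot\,,g)$. For our two cocycles this cochain has values in $M_1$. So all of $\HH^2(I,\F)$ vanishes in $\HH^2(I,M_1)$.

Finally, let $u$ be conjugate to $u_+$ or $u_-$ in $I$. It has order $p$ in $I/I'$, so $M_2$ is free over $\F[u]/(u-1)^p$. Therefore $M_1\subset(u-1)^{p-3}M_2\subset(u-1)M_2$. For the closed subgroup $U\cong\Z_p$ generated by $u$ we have $\HH^1(U,M_n)=M_n/(u-1)M_n$. Altogether we have shown:

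\textbf{Lemma 1.}
\begin{enumerate}[(i)]
\item A central extension of $I$ by $\Z/p$ splits if $U^+$ and $U^-$ lift to subgroups which are normalised by a preimage of $t$.
\item The map $\HH^2(I,\F)\rightarrow\HH^2(I,M_1)$ is zero.
\item The map $\HH^1(U,M_1)\rightarrow\HH^1(U,M_2)$ is zero for every conjugate $U$ of $U^+$ or $U^-$ in $I$.
\end{enumerate}

These subgroups are the ones which occur in the geometry. Indeed, $I$ has two orbits on $\mathbb{P}^1(\Z_p)$, with stabilisers $\langle t\rangle U^+$ and $\langle t\rangle U^-$. The image of $\pi_s$ in $I$ is the stabiliser of a point above $s$ in the tower of the $\XX_j$. By (M2) it is all of $I$ if $s$ is supersingular, and a conjugate of $U^+$ or $U^-$ otherwise.

\section{The $q$-expansion principle}

Our first goal is to prove $Z(A)=\varinjlim\HH^1(\XX_j,A)$. A torsor on $\XX_j$ becomes trivial over the strictly henselian ring $\bigcup_F\OO_F[[q^{1/p^j}]]$, which gives one inclusion. For the other one, let $x\in Z(A)$. We may assume that $A$ is finite. By (\ref{leray}) we have to show that all stalks of $x$ in $\Psi^1(C(K,A))$ vanish.

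\subsection{The ordinary points}

Represent $x$ by an $A$-torsor on some $Y(p^j)$. Each step of the tower multiplies the ramification indices of all cusps by $p$. After increasing $j$, the torsor therefore extends over the cusps of the generic fibre. On each of the finitely many discs above $\infty$, it is split by enlarging $F$ and extracting a $p^m$-th root of the parameter, since $x\in Z(A)$. Replacing $j$ by $j+m$, we can assume that it is defined over $F$ and trivial over $\OO_F[[q^{1/p^j}]][\frac1p]$ at every cusp above $\infty$.

Now take the normalisation of the model over $\OO_F$ in this torsor. Normalisation commutes with completion for excellent rings, so the cover is \'etale at the cusps above $\infty$ in the special fibre. Every Igusa curve contains such a cusp. Hence the cover is \'etale in codimension one. By (M1) and the purity of the branch locus, it is \'etale outside the supersingular points. In particular, the stalks of $x$ vanish there.

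\subsection{The supersingular points}

Let $s$ be a supersingular point of $\XX_K$, and let $\pi'$ be the kernel of the surjection $\pi_s\rightarrow I$. The two branches of the special fibre at $s$ have decomposition groups $\Delta^\pm$ and inertia groups $J^\pm$ in $\pi_s$. By (M2) we can choose them so that $\Delta^\pm$ maps onto $\langle t\rangle U^\pm$ and $J^\pm$ onto $U^\pm$.

On each component of $\tilde Y$, the stalk of $x$ is a continuous homomorphism $\pi'\rightarrow A$. By section 4.1 it vanishes on the intersection of $\pi'$ with every conjugate of $J^\pm$. We claim that all such homomorphisms are zero. It suffices to prove this for $A=\F_p$. The homomorphisms in question form a discrete module over the pro-$p$ group $I$. If it is non-zero, it contains a non-zero invariant $\eta$.

Then $\tilde I=\pi_s/\ker\eta$ is a central extension of $I$ by $\Z/p$. The image of $J^\pm$ in $\tilde I$ maps isomorphically onto $U^\pm$, and it is normalised by the image of $\Delta^\pm$. By Lemma 1 (i) the extension splits, so $\eta$ extends to a character of $\pi_s$. On $J^\pm$ this character factors through $U^\pm$. After subtracting multiples of $b$ and $c$, it vanishes on both $J^+$ and $J^-$. We obtain a connected cyclic cover of degree $p$ which is \'etale at the generic points of both branches.

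This cover descends to a finite extension $F$ of $\Q_p^{\mathrm{ur}}(\zeta_p)$ with uniformiser $\varpi_F$. By (M3) it extends to an \'etale cover of the punctured spectrum of the strict henselisation of $\OO_F[z_1,z_2]/(z_1z_2-\varpi_F^m)$ for some $m$. We pull it back along $z_1=y_1^m$, $z_2=y_2^m$ to the strict henselisation of $\OO_F[y_1,y_2]/(y_1y_2-\varpi_F)$. This ring is regular, so the pull-back is trivial by purity. Over $\bar\Q_p$ our cover is therefore a quotient of the Kummer cover given by $z_1^{1/m}$, i.e. it is given by $z_1^{1/p}$. But $z_1$ is not a $p$-th power in any separable extension of the function field of the branch $z_2=0$. This contradicts \'etaleness and proves the claim.

We have now identified $Z(A)$, and we note three consequences. Firstly, $Q(A)=\HH^0(\Psi^1(C(K,A)))$ by (\ref{leray}). The sheaf $\Psi^0(C(K,A))$ is exact in $A$, since its stalks are spaces of locally constant functions. Hence $Q(A)$ is left exact in $A$. Secondly, the Hecke correspondences prime to $p$ extend by normalisation to finite correspondences on $\XX_j$. Pull-backs and traces along finite maps preserve the classes which vanish on all strict henselisations, so they preserve $Z(A)$. Thirdly, $\Gal(\bar\Q_p/\Q_p^{\mathrm{ab}})$ acts trivially on the special fibre of $\XX_j$ by (M1), and this fibre computes $\HH^1(\XX_j,A)$. This proves

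\textbf{Proposition 2.}\newline
For every torsion $\OO$-module $A$ we have $Z(A)=\varinjlim\HH^1(\XX_j,A)$. This submodule is stable under the operators $T_\ell$ and $\langle d\rangle$, and $\Gal(\bar\Q_p/\Q_p^{\mathrm{ab}})$ acts trivially on it. Moreover, $Q(\F)$ is the $\varpi$-torsion of $Q(L/\OO)$.

\subsection{The invariants of $K$}

We now show that every $K$-invariant element of $Q(\F)$ comes from $Y_{K'}$. On one component of $\tilde Y$, such an element is a section $\xi$ of $\Psi^1(C(I,\F))$. Here the monodromy acts by right translation, and $\xi$ is invariant under left translation.

Let $s$ be any geometric point of the special fibre. Denote the image and the kernel of $\pi_s\rightarrow I$ by $I_s$ and $\pi'$. For every $M$ there is an exact sequence
\begin{equation}\label{infres}
0\rightarrow\HH^1(I_s,M)\rightarrow\HH^1(\pi_s,M)\rightarrow\Hom(\pi',M)^{I_s}\rightarrow\HH^2(I_s,M).
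\end{equation}
For $M=C(I,\F)$ the outer terms vanish. The stalk $\xi_s$ is thus a homomorphism, and by invariance its values are constant functions. So $\xi_s\in\Hom(\pi',\F)^{I_s}$. Its image in $\HH^2(I_s,M_1)$ is zero: for $I_s=I$ this is Lemma 1 (ii), and otherwise $I_s\cong\Z_p$ has cohomological dimension one. Therefore $\xi$ lies locally in the image of $\Psi^1(M_1)$.

Let $\mathcal{J}$ be the image of the sheaf $\Psi^1(M_1)$ in $\Psi^1(M_2)$. By (\ref{infres}), the kernel of $\Psi^1(M_1)\rightarrow\Psi^1(C(I,\F))$ has the stalks $\HH^1(I_s,M_1)$. Lemma 1 (iii) now shows that $\mathcal{J}\rightarrow\Psi^1(C(I,\F))$ is injective outside the supersingular points. Its kernel has finite support and hence no $\HH^1$. So $\xi$ lifts to a global section of $\mathcal{J}\subset\Psi^1(M_2)$. By (\ref{leray}) it lifts further to $\HH^1(Y_K,M_2)=\HH^1(Y_{K'},\F)$.

The image of this lift in $Q(\F)$ agrees with the given element on one component of $\tilde Y$. Both are invariant under $D$, so they are equal. We obtain

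\textbf{Proposition 3.}\newline
The space $Q(\F)^K$ is contained in the image of $\HH^1(Y_{K'},\F)$.

\section{The Galois representations}

Let $k\geq 2$ and let $\chi$ be a character mod $N$. We take $L$ so large that it contains the coefficients of all newforms of weight $k$ and level dividing $N$. Let $\EE\neq 0$ be the space of all $h\in S_k(\Gamma_1(N),L)$ with character $\chi$ and $T_ph=\lambda h$. For $h\in\EE$ and $p\nmid n$ we have
\begin{equation}\label{euler}
a_{np^m}(h)=\lambda_m\,a_n(h),\qquad\text{where}\quad\sum_{m\geq 0}\lambda_mX^m=(1-\lambda X+\chi(p)p^{k-1}X^2)^{-1}.
\end{equation}
In this section we assume that $\lambda$ is not a unit. Our aim is to recognise, by means of $Q(L/\OO)$, which forms in $\EE$ have integral coefficients.

\subsection{The representation at $p$}

Let $\mathcal{F}$ be the $L$-adic sheaf on $Y$ of homogeneous polynomial functions of degree $k-2$ on the Tate module. Isogenies act on $\mathcal{F}$ by pull-back. This defines $T_\ell$ on $\HH^1(Y,\mathcal{F})$ for all primes $\ell$, including $p$. By \cite{D}, the parabolic part of this group is a direct sum of two-dimensional Galois representations $V_f$. Here $f$ runs through the newforms of level dividing $N$, each with its multiplicity in $S_k(\Gamma_1(N))$. By \cite{Sc} and \cite{Sa}, $V_f$ is crystalline at $p$ and its filtration jumps at $0$ and $k-1$. The characteristic polynomial of its Frobenius $\varphi$ is $X^2-a_p(f)X+\chi_f(p)p^{k-1}$. Depending on conventions, one has to twist here by a fixed power of the character $\chi_f$ of $f$, which makes no difference in what follows.

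Suppose that $a_p(f)=\lambda$ and $\chi_f=\chi$. Then both eigenvalues of $\varphi$ have valuation strictly between $0$ and $k-1$. By weak admissibility, $V_f$ is absolutely irreducible under $\GG$, and a generator $v$ of $\mathrm{Fil}^{k-1}$ is not an eigenvector of $\varphi$. In the basis $v,\varphi v$, the filtered $\varphi$-module depends only on $k,\lambda$ and $\chi(p)$. So all these $V_f$ restrict to one and the same representation $V$ of $\GG$. The eigenspace for $(\chi,\lambda)$ in parabolic cohomology therefore has the form
\[
V\otimes\EE',\qquad \dim\EE'=\dim\EE,
\]
with the Hecke operators acting on $\EE'$. By the Hodge-Tate decomposition and Tate's theorem,
\begin{equation}\label{tate}
\dim_L\Hom_{L[\GG]}\big(V,(\Cp\otimes_{\Q_p}L)(m)\big)=\begin{cases}1&\text{if }m=0\text{ or }m=1-k,\\0&\text{otherwise.}\end{cases}
\end{equation}
We fix a non-zero such homomorphism $\theta$ for $m=1-k$.

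\subsection{The restriction to the cusp}

Put $S=\mathrm{Sym}^{k-2}L^2\otimes V$, with $G$ acting on the first factor. This factor has the basis $w_j=e_1^{k-2-j}e_2^j$ for $0\leq j\leq k-2$. On $\tilde Y$, evaluation at $\alpha(w)$ is a map $\mathcal{F}\rightarrow L$ for every $w\in\mathrm{Sym}^{k-2}L^2$. Applying it to classes in $V\otimes\EE'$, we get maps
\[
\Phi:S\otimes\EE'\rightarrow H(L/\OO)\qquad\text{and}\qquad r:S\otimes\EE'\rightarrow R=\HH^1(\DD_\infty,L),
\]
the first by reduction mod $\OO$ and the second by pull-back along $\tau$. By (\ref{kummer}) we have $R=R^\circ[\frac1p]$ with $R^\circ=\varprojlim(\Lambda_\infty\otimes\OO/p^m)(-1)$. The map $\Phi$ commutes with $G$, $\GG$ and the $T_\ell$ for $\ell\neq p$, and $\langle d\rangle$ acts on its image as $\chi(d)d^{k-2}$. By definition of $Z$,
\begin{equation}\label{crit}
\Phi(s\otimes h)\in Z(L/\OO)\quad\Longleftrightarrow\quad r(gs\otimes h)\in R^\circ\text{ for all }g\in G.
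\end{equation}

We let $U^+$ act on $R$ through $\Gal(\DD_\infty/\DD)$, where $u_+$ sends $q^{1/p^j}$ to $\zeta_{p^j}q^{1/p^j}$. The group $\GG$ acts on $\DD_\infty$ through the coefficients. Let $\chi_{\mathrm{cyc}}$ denote the cyclotomic character. We call a linear map $W:S\rightarrow R$ \emph{equivariant} if it commutes with $U^+$ and satisfies
\[
\gamma\,W(w\otimes v)=W\big(\diag(\chi_{\mathrm{cyc}}(\gamma),1)\,w\otimes\gamma v\big)\qquad\text{for }\gamma\in\GG.
\]
These are the rules by which the basis $\varepsilon,(q^{1/p^j})_j$ transforms. So $r(\,\cdot\otimes h)$ is equivariant for every $h\in\EE'$.

As $U^+$ has cohomological dimension one, every $U^+$-invariant class mod $p^m$ comes from $\DD$. By (\ref{kummer}), the invariants in $R$ are therefore $(\hat\Lambda\otimes_{\Z_p} L)(-1)$, where $\hat\Lambda$ is the $p$-adic completion of $\Lambda$. The logarithmic derivative $\partial u=\frac{q}{u}\frac{du}{dq}$ induces a map
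\[
\partial:R^{U^+}\rightarrow(\Cp\otimes_{\Q_p}L)(-1)[[q]]
\]
which commutes with $\GG$. This map is injective. To see this, let $(u_m)$ be a sequence in $\Lambda$ such that $u_{m+1}/u_m$ is a $p^m$-th power and $\partial u_m\rightarrow 0$. Then $u_m\rightarrow 1$ coefficientwise. For $n\rightarrow\infty$, the integral series $(u_n/u_m)^{1/p^m}$ thus converge coefficientwise to $u_m^{-1/p^m}$. So $u_m$ is a $p^m$-th power in $\Lambda$, as required.

We deduce the following uniqueness property:
\begin{equation}\label{unique}
\text{An equivariant map $W$ which vanishes on $w_0\otimes V$ is zero.}
\end{equation}
Indeed, let $1\leq j\leq k-2$ and assume that $W$ vanishes on $w_m\otimes V$ for all $m<j$. Then $W(w_j\otimes V)$ consists of $U^+$-invariants. Each coefficient of $\partial W(w_j\otimes\,\cdot\,)$ is a $\GG$-homomorphism from $V$ to $(\Cp\otimes L)(j+1-k)$. It is zero by (\ref{tate}), and (\ref{unique}) follows by induction.

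\subsection{The Fourier coefficients}

The elements of $r(w_0\otimes V\otimes\EE')$ are $U^+$-invariant. By (\ref{tate}), each $h\in\EE'$ therefore has a unique series $\iota(h)\in qL[[q]]$ with
\[
\partial\, r(w_0\otimes v\otimes h)=\theta(v)\,\iota(h)\qquad\text{for all }v\in V.
\]
We claim that $\iota$ is an isomorphism of Hecke modules from $\EE'$ to $\EE$.

The left-hand side can be computed on $\DD$. One evaluates the class at $\varepsilon$, drops the factor $q^\Z$ in (\ref{kummer}) and applies $\partial$. Over $\DD$, the correspondence $T_\ell$ has the following two parts, also for $\ell=p$. The first is the isogeny to the Tate curve with parameter $q^{1/\ell}$, induced by the identity of $\mathbb{G}_m$. It fixes $i$ and $\varepsilon$. The trace acts on units as the norm, so this part contributes $\bU_\ell$. The second part occurs for $\ell\nmid N$. It is the isogeny to the Tate curve with parameter $q^\ell$, induced by the $\ell$-th power map. It multiplies $i$ and $\varepsilon$ by $\ell$, giving a factor $\chi(\ell)\ell^{k-2}$, and we have $\partial(u(q^\ell))=\ell\,\bV_\ell\partial u$. In total,
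\[
\iota(T_\ell h)=(\bU_\ell+\chi(\ell)\ell^{k-1}\bV_\ell)\,\iota(h)\qquad\text{for all primes }\ell.
\]
Hence $a_n(\iota(h))=a_1(\iota(T_nh))$ for all $n$. By the duality between cusp forms and their Hecke algebra, $\iota(h)$ is a cusp form, and it lies in $\EE$.

Suppose that $\iota(h)=0$ with $h\neq 0$. Then $r(S\otimes h)=0$ by (\ref{unique}), so $\Phi(S\otimes h)\subset Z(L/\OO)$. Let $\gamma\in\Gal(\bar\Q_p/\Q_p^{\mathrm{ab}})$ and $v\in V$. By Proposition 2, $\Phi(w\otimes(\gamma v-v)\otimes h)=0$ for all $w\in\mathrm{Sym}^{k-2}L^2$. As we may scale $w$ arbitrarily, the class $(\gamma v-v)\otimes h$ vanishes on $\tilde Y$. It thus comes from $\HH^1(\SL_2(\Z_p),(\mathrm{Sym}^{k-2}L^2)^\vee)$. This group is zero by Lazard's comparison with Lie algebra cohomology \cite{L} and Whitehead's lemma. So $\GG$ acts on $V$ through an abelian quotient, contrary to absolute irreducibility. Therefore $\iota$ is injective, and the claim follows by comparing dimensions. From now on we identify $\EE'$ with $\EE$.

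It remains to separate the Fourier coefficients on all of $R$. For $p\nmid n$ there is an endomorphism $P_n$ of $\Lambda_\infty$, characterised by
\[
\partial u=\sum_{\nu}c_\nu q^\nu\quad\Longrightarrow\quad\partial(P_nu)=\sum_{m\in\Z}c_{np^m}q^{p^m}.
\]
For fixed $F$ and $j$, the $P_n$ are the components of the standard isomorphism from the big Witt vectors of $\OO_F$ to a product of copies of the $p$-typical ones (cf. \cite[\S 1]{H}). Together with the remark on roots in section 2.3, this shows that $u$ is a $p$-th power if all $P_nu$ are. In other words, the $P_n$ have no common kernel on $R^\circ/\varpi R^\circ$. For $y\in R$ we conclude
\begin{equation}\label{integral}
y\in R^\circ\quad\Longleftrightarrow\quad P_ny\in R^\circ\text{ for all $n$ prime to $p$}.
\end{equation}

By their definition, the $P_n$ commute with $\GG$ and satisfy $P_nu_+=u_+^nP_n$. The matrix $\delta_n=\diag(1,n)\in G$ fixes $w_0$ and satisfies $\delta_nu_+=u_+^{1/n}\delta_n$. Hence the map $s\mapsto P_n\,r(\delta_ns\otimes h)$ is equivariant. By (\ref{euler}), its value at $w_0\otimes v$ has the logarithmic derivative
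\[
a_n(h)\,\theta(v)\sum_{m\geq 0}\lambda_mq^{p^m}.
\]
This depends on $n$ and $h$ only through the scalar $a_n(h)$, which is not always zero. By (\ref{unique}) there is thus a single map $W\neq 0$ such that
\[
P_n\,r(\delta_ns\otimes h)=a_n(h)\,W(s)\qquad\text{for all }s\in S,~h\in\EE\text{ and }p\nmid n.
\]
Let $S^\circ$ consist of all $s\in S$ with $W(gs)\in R^\circ$ for every $g\in G$. This is a $G$-stable $\OO$-submodule which contains a lattice. It is different from $S$, because $R^\circ$ contains no line. Combining the last formula with (\ref{crit}) and (\ref{integral}), we arrive at

\textbf{Proposition 4.}\newline
Assume that $\lambda$ is not a unit. Then there is an open $G$-stable $\OO$-submodule $S^\circ\neq S$ such that, for all $s\in S$ and $h\in\EE$,
\[
\Phi(s\otimes h)\in Z(L/\OO)\quad\Longleftrightarrow\quad a_n(h)\,s\in S^\circ\text{ for all $n$ prime to $p$}.
\]

\section{The bound}

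Let $\EE^\circ$ be the lattice of forms in $\EE$ with coefficients in $\OO$, and let $h\in\EE^\circ$ have non-zero reduction $\bar h$. We are going to show that $a_n(h)$ is a unit for some $n\leq B$. By (\ref{euler}) we know that $a_n(h)$ is a unit for some $n$ prime to $p$.

\subsection{The non-ordinary case}

Assume that $\lambda$ is not a unit. The $\varpi$-torsion of $S/S^\circ$ is a non-zero finite $\F$-vector space with a continuous action of $K$. The kernel of $\det:K\rightarrow\F_p^\times$ is a pro-$p$ group, so this space contains an eigenvector for $K$. Let $s\in S$ represent it, and let $\det^e$ be its character. By Propositions 2 and 4, $\Phi(s\otimes\,\cdot\,)$ induces an injection of $\EE^\circ/\varpi\EE^\circ$ into $Q(\F)$.

The Weil pairing of $\alpha(e_1)$ and $\alpha(e_2)$ mod $p$ gives a locally constant function $\omega:\tilde Y\rightarrow\F_p^\times$. It is multiplied by $\det g$ under $g\in G$, and by $\ell$ under an isogeny of degree $\ell$. Multiplication by $\omega$ preserves $Z(\F)$. We obtain an injection
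\[
\kappa:\EE^\circ/\varpi\EE^\circ\rightarrow Q(\F)^K,\qquad \kappa=\omega^{-e}\,\Phi(s\otimes\,\cdot\,).
\]
It satisfies $T_\ell\kappa=\ell^{-e}\kappa T_\ell$ for $\ell\neq p$, and $\langle d\rangle\kappa=\chi'(d)\kappa$ with $\chi'(d)=\chi(d)d^{k-2-2e}$. Define $T_n$ on $Q(\F)$ by the recursion of weight 2. Since $\ell\chi'(\ell)=\ell^{-2e}\chi(\ell)\ell^{k-1}$, we get $T_n\kappa=n^{-e}\kappa T_n$ for all $n$ prime to $p$.

Let $\mathcal{M}$ be the space of modular forms of weight 2 for $\Gamma'$ with rational coefficients. It is stable under the $T_n$ and $\langle d\rangle$ (cf. \cite[\S 12]{DI}). Let $\mathbb{T}\subset\mathrm{End}(\mathcal{M})$ be the ring generated by the $\langle d\rangle$ and the $T_n$ with $p\nmid n$. By the Eichler-Shimura isomorphism, $\mathbb{T}$ is a free $\Z$-module of finite rank and acts on $\HH^1(Y_{K'},\F)$. By Proposition 3 it therefore acts on the image of $\kappa$. So there is an additive map
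\[
\mathbb{T}\rightarrow\F,\qquad T\mapsto a_1(\kappa^{-1}T\kappa\,\bar h),
\]
and it sends $T_n\langle d\rangle$ to $\chi'(d)n^{-e}a_n(\bar h)$. We lift it to an additive map $\mathbb{T}\rightarrow\OO$.

We want to represent this map by a modular form. Let $\mathcal{M}^0\subset\mathcal{M}$ be the subspace defined by $a_n=0$ for all $n\geq 0$ divisible by $p$. The operator $\bU_p$ maps $\mathcal{M}$ to forms for $\Gamma_1(Np^2)$, so $1-\bV_p\bU_p$ is a projection of $\mathcal{M}$ onto $\mathcal{M}^0$. Both this projection and $\bU_p$ commute with $\mathbb{T}$. If $T\in\mathbb{T}$ kills $\mathcal{M}^0$, then $(1-\bV_p\bU_p)\bU_p^mTf=0$ for all $f\in\mathcal{M}$ and $m\geq 0$. Then $Tf$ is constant and hence zero. Thus $\mathbb{T}$ acts faithfully on $\mathcal{M}^0$. As $a_1(T_nf)=a_n(f)$, it follows that $(T,f)\mapsto a_1(Tf)$ is a perfect pairing between $\mathbb{T}\otimes\Q$ and $\mathcal{M}^0$.

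Let $f\in\mathcal{M}^0\otimes L$ correspond to our map $\mathbb{T}\rightarrow\OO$. All forms $\langle d\rangle f$ have coefficients in $\OO$, and
\[
\langle d\rangle f\equiv\chi'(d)\sum_{p\nmid n}n^{-e}a_n(h)q^n \bmod\varpi.
\]
Let $\nu$ be the order of vanishing of this non-zero series, and put $m=\#(\Z/Np^2)^\times$. The product of the $m$ forms $\langle d\rangle f$ is a form of weight $2m$ for $\Gamma_0(Np^3)$. Its reduction vanishes to order exactly $m\nu$. Sturm's theorem \cite{St} bounds the order of a non-zero reduction by the weight times the index, divided by 12. Hence
\[
\nu\leq\frac{\psi(Np^3)}{6}=B.
\]

\subsection{The ordinary case}

If $\lambda$ is a unit, a classical argument of Serre applies (cf. \cite{Jo}). Let $w$ be the filtration of $\bar h$, i.e. the least weight of a mod $p$ form of level $N$ with this $q$-expansion. By \cite{K}, the operator $\Theta=q\frac{d}{dq}$ raises the filtration by at most $p+1$, and $\bV_p$ multiplies it by $p$. Since $\bU_p\bar h=\bar\lambda\bar h$, we have
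\[
\bar\lambda\,\bV_p\bar h=\bar h-\Theta^{p-1}\bar h.
\]
This gives $pw\leq w+p^2-1$, so $w\leq p+1$. The form of weight $w$ is again an eigenvector of the diamond operators. It therefore vanishes to the same order at all $\frac12\#(\Z/N)^\times$ translates of the cusp $\infty$. Its divisor on $X_1(N)$ has degree $\frac{w}{24}\,\psi(N)\,\#(\Z/N)^\times$. So the order at $\infty$ is at most $(p+1)\psi(N)/12$, which is less than $B$.

To pass to complex forms, note that the eigenspaces of $T_p$ and the conditions $a_n=0$ are defined over $\bar\Q$. A non-zero form with algebraic coefficients has bounded denominators, so it can be scaled to have non-zero reduction. This completes the proof of

\textbf{Theorem 5.}\newline
Let $N\geq 5$, let $p\geq 5$ be a prime not dividing $N$, and put $B=p^2(p+1)\psi(N)/6$. Let $h\neq 0$ be a cusp form of level $N$, character $\chi$ and weight $k\geq 2$ which is an eigenvector of $T_p$. Then $a_n(h)\neq 0$ for some $n\leq B$. If the coefficients of $h$ are algebraic, then their minimal valuation at any prime above $p$ is attained for some $n\leq B$.

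For fixed $p$, the dependence on $N$ is best possible up to a factor $O(\log\log N)$. Indeed, if $f$ is a normalised cuspidal eigenform of level one, then $f(q^N)$ is an eigenvector of $T_p$ which vanishes to order $N$.

\subsection{The newforms}

Let $f$ and $g$ be newforms of levels dividing $N$, with character $\chi$ and weights $k,k'\geq 2$. Assume that $a_n(f)=a_n(g)$ for all $n\leq B$. Since $p^2\leq B$, the relation $a_p^2-a_{p^2}=\chi(p)p^{k-1}$ gives $k=k'$, as in \cite{M}. Then $f-g$ is annihilated by $T_p-a_p(f)$, so it vanishes by Theorem 5.

We can apply this in particular to a Galois conjugate $g=f^\sigma$, where $\sigma$ fixes the values of $\chi$ and the $a_\ell(f)$ for all primes $\ell\leq B$. It follows that $\sigma$ fixes every coefficient of $f$.

Finally, the least prime $p\geq 5$ not dividing $N$ is $O(\log N)$, and $\psi(N)=O(N\log\log N)$. The levels below 5 divide 6 or 8, for which $p=5$ gives $B=300$. Our main result thus reads as follows.

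\textbf{Theorem 6.}\newline
Let $N$, $p$ and $B$ be as in Theorem 5, and let $\chi$ be a character mod $N$. Among all newforms of level dividing $N$, character $\chi$ and arbitrary weight $k\geq 2$, each one is determined by its coefficients $a_n$ for $n\leq B$. Its coefficient field is generated over $\Q(\chi)$ by the $a_\ell$ for the primes $\ell\leq B$. In particular, for every $k$,
\[
n_0(N,k)\leq 25\,\psi(N)\quad\text{if }5\nmid N,\qquad\text{and}\qquad n_0(N,k)=O\big(N(\log N)^3\log\log N\big)
\]
in general, with an absolute implied constant. For the levels 1 to 4, the first 300 coefficients suffice.

\end{document}
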